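\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ht}[1]{\langle #1\rangle}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Po}{\mathcal P}
\newcommand{\T}{\mathbf T}

\title[Critical quasilinear systems]{Critical quasilinear systems with two different exponents: a Liouville theorem and a Schoen-type Harnack inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study positive solutions of the cooperative system
$$-\Delta_{p_1}u_1=\partial_1F(u_1,u_2),\qquad -\Delta_{p_2}u_2=\partial_2F(u_1,u_2),$$
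where $1<p_1,p_2<n$ are arbitrary and $F$ is invariant under the critical scaling. We prove that every positive entire solution is radially symmetric and has finite energy. Nothing is assumed at infinity. We also prove a Schoen-type Harnack inequality for local solutions.

When $p_1\ne p_2$, neither a Kelvin transform, nor an explicit bubble, nor a Bochner identity is available. We replace them by a stress inequality for the minimum of a solution over line segments, and by a comparison of Pohozaev fluxes with an exterior Dirichlet problem. The first tool also shows that, in any cooperative gradient system with nonnegative sources, a nonnegative solution whose Dirichlet energy grows sublinearly has radial components.
\end{abstract}

\maketitle

\section{Introduction and main results}

Caffarelli--Gidas--Spruck \cite{CGS} classified all positive entire solutions of $-\Delta u=u^{\frac{n+2}{n-2}}$; see also \cite{CL91}. The local counterpart of their theorem is Schoen's Harnack inequality, for which we refer to \cite{LZ}. The proofs use the Kelvin transform, and they extend to cooperative semilinear systems \cite{CL09,GL}.

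For the equation
\begin{equation}\label{eq:scalar}
-\Delta_pu=u^{p^*-1},\qquad p^*=\frac{np}{n-p},
\end{equation}
solutions of finite energy were classified in \cite{DMMS,V,S}. The energy assumption was removed by Ou \cite{O} for $p>(n+1)/3$. It was removed for all $1<p<n$ by Zhang \cite{Z}, who used \cite{CG,QZ}, allowed a monotone coefficient, and also proved the Harnack inequality. An anisotropic version is due to Le \cite{Le}. The approach of \cite{O,Z} rests on a differential identity whose equality case is the explicit Aubin--Talenti profile.

Much less is known for quasilinear systems. Cheng--Dai--Liu \cite{CDL} treat finite-energy solutions of a critical Schr\"odinger-type system with a single exponent $p$. For two different exponents, Bidaut-V\'eron--Giacomini \cite{BG} studied radial solutions of systems with power nonlinearities. In that case the components have different scaling weights, so the system does not reduce to \eqref{eq:scalar}, and no explicit profile is known on which to model an identity.

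This paper proves the Liouville theorem and the Harnack inequality in that setting. Let $1<p_1,p_2<n$, and put
$$
a_i:=\frac{n-p_i}{p_i},\qquad \alpha_i:=\frac{n-p_i}{p_i-1},\qquad p:=\max\{p_1,p_2\},\qquad p':=\frac p{p-1}.
$$
We consider
\begin{equation}\label{eq:system}
-\Delta_{p_i}u_i=f_i(U),\qquad U=(u_1,u_2),\qquad f_i:=\partial_iF,
\end{equation}
where $F\in C^1([0,\infty)^2)$ satisfies the following conditions.
\begin{itemize}
\item[(F1)] $F(\lambda^{a_1}u_1,\lambda^{a_2}u_2)=\lambda^nF(u_1,u_2)$ for all $\lambda>0$.
\item[(F2)] Each $f_i$ is nondecreasing in both variables. On $(0,\infty)^2$, $f_1$ is strictly increasing in $u_2$ and $f_2$ is strictly increasing in $u_1$. Moreover, $f_1(1,0)>0$ and $f_2(0,1)>0$.
\item[(F3)] There are $s_i\in[1,p_i^*)$ and $c_i>0$ such that, as $\tau\to0^+$,
$$f_1(\tau,1)=(c_1+o(1))\tau^{s_1-1},\qquad f_2(1,\tau)=(c_2+o(1))\tau^{s_2-1}.$$
\end{itemize}
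The model case is
\begin{equation}\label{eq:model}
\begin{cases}
-\Delta_{p_1}u=\mu_1u^{p_1^*-1}+\beta s_1u^{s_1-1}v^{s_2},\\
-\Delta_{p_2}v=\mu_2v^{p_2^*-1}+\beta s_2u^{s_1}v^{s_2-1},
\end{cases}
\qquad \frac{s_1}{p_1^*}+\frac{s_2}{p_2^*}=1,
\end{equation}
with any $\mu_1,\mu_2,\beta>0$ and $s_1,s_2\ge1$. Finite sums of such coupling terms are allowed. Another example, available for all $p_1,p_2$, is $F=(u_1^{\theta/a_1}+u_2^{\theta/a_2})^{n/\theta}$ with $\max a_i\le\theta<n$.

A \emph{solution} will always mean a nonnegative, locally bounded weak solution. It is \emph{positive} if all its components are positive.

\begin{thm}\label{thm:liouville}
Assume {\rm(F1)--(F3)}, and let $U$ be a positive solution of \eqref{eq:system} in $\R^n$. Then $u_1$ and $u_2$ are radially symmetric and strictly decreasing about the same point. Moreover,
$$
\int_{\R^n}\bigl(|\nabla u_i|^{p_i}+u_i^{p_i^*}\bigr)\,dx<\infty,
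\qquad u_i(x)\le C_U(1+|x|)^{-p'a_i}\qquad(i=1,2).
$$
\end{thm}

\begin{thm}\label{thm:harnack}
Assume {\rm(F1)--(F3)}. There is $C=C(n,p_1,p_2,F)$ such that every positive solution of \eqref{eq:system} in $B_{3R}$ satisfies
\begin{equation}\label{eq:harnack}
\Bigl(\max_{i}\ \sup_{B_R}u_i^{1/a_i}\Bigr)\Bigl(\min_{i}\ \inf_{B_{2R}}u_i^{1/a_i}\Bigr)^{p-1}\le CR^{-p}.
\end{equation}
\end{thm}

Take $p_1=p_2$, $f_1=f_2=(\frac{u_1+u_2}2)^{p^*-1}$ and $U=(u,u)$. Then Theorem~\ref{thm:liouville} gives the classification for \eqref{eq:scalar}, and \eqref{eq:harnack} becomes $(\sup_{B_R}u)(\inf_{B_{2R}}u)^{p-1}\le CR^{p-n}$. We thus obtain a new proof of the pure-power results of \cite{Z}, which uses neither \cite{Z,CG} nor the finite-energy classification.

The symmetry comes from the next result. It needs no homogeneity, no Lipschitz condition and no decay, and it allows any number of components.

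\begin{thm}\label{thm:sublinear}
Let $1<p_1,\dots,p_d<n$ and $F\in C^1([0,\infty)^d)$. Suppose that each $f_i=\partial_iF$ is nonnegative, and nondecreasing in $u_j$ for $j\ne i$. Let $U$ be a solution of $-\Delta_{p_i}u_i=f_i(U)$, $1\le i\le d$, in $\R^n$ with
\begin{equation}\label{eq:sublinear}
\liminf_{R\to\infty}\frac1R\sum_{i=1}^d\int_{B_R}|\nabla u_i|^{p_i}\,dx=0.
\end{equation}
Then each $u_i$ is radially symmetric and nonincreasing about some point.
\end{thm}

Condition \eqref{eq:sublinear} cannot be relaxed to linear growth. Indeed, if $p<n-1$, an Aubin--Talenti profile of $\R^{n-1}$, viewed as a function on $\R^n$, is a counterexample.

\begin{rem}
Theorem~\ref{thm:liouville} reduces \eqref{eq:system} to an ordinary differential system. We do not determine the number of radial profiles, and we do not claim that the exponent in \eqref{eq:harnack} is optimal when $p_1\ne p_2$. Theorems~\ref{thm:liouville} and~\ref{thm:harnack} do not cover three or more components, systems without self-interaction, or the monotone coefficients of \cite{Z}.
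\end{rem}

\subsection{Main ideas}

Fix a hyperplane $\Pi$ with unit normal $e$, and set
$$w_i(y,r)=\min_{|s|\le r}u_i(y+se),\qquad y\in\Pi,\quad r>0.$$
By cooperativity, $(w_i)$ is a supersolution of the same system in a half-space, and it decreases in $r$. Testing with $-\partial_rw_i$ bounds the normal stress of $U$ on $\Pi$ from above, with a nonnegative defect. The defect vanishes for all $\Pi$ only if the components are radial. This gives Theorem~\ref{thm:sublinear}.

For a critical system, the average of the normal stress over all directions is a divergence. Hence the total defect is small compared with the number of concentration points, and some blow-up limit is radial.

It remains to show that a solution which is close to a radial one on a large ball is itself radial. We use the dilation fields $Z_i=a_iu_i+x\cdot\nabla u_i$. If both are negative on a sphere, the Pohozaev flux through that sphere is strictly monotone in the normal derivatives. It vanishes both for $U$ and for the minimal exterior solution with the same boundary values, so the two must coincide. Such a sphere is found by a Hamiltonian argument, which needs no knowledge of the profile. When one component disappears in the limit, we compute the sign of its first-order contribution to the flux.

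Several ideas come from earlier work. Midpoints of superlevel intervals, and the local symmetry they detect, go back to Brock's continuous Steiner symmetrization \cite{Br}. A symmetrization argument for isolated singularities of quasilinear equations appears in \cite{XY}. Interval comparisons without decay were introduced in the proof of the Lane--Emden conjecture \cite{OAI}. Our overall plan (a defect, the threshold $o(R)$, an isolation theorem and doubling) is the one Guo--Hu--Peng--Yuan \cite{GHPY} used for the critical Lane--Emden system. The arguments of \cite{OAI,GHPY} rely on the Newtonian kernel, and \cite{GHPY} also uses the uniqueness and asymptotics of the ground state. These are not available here. The point selection, and the idea of playing the Pohozaev identity against a positive background, come from \cite{QZ,Z}.

\subsection{Organization of the paper}
Section~\ref{sec:pre} collects standard facts. Section~\ref{sec:sym} proves the stress inequality and Theorem~\ref{thm:sublinear}. Section~\ref{sec:limit} produces a radial blow-up limit. Section~\ref{sec:iso} proves the isolation result and then Theorems~\ref{thm:liouville} and~\ref{thm:harnack}.

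\section{Preliminaries}\label{sec:pre}

When a statement concerns one component, we often omit the index on $u_i$ and $a_i$, and write $q$ for its exponent $p_i$. We use the identities
$$aq=n-q,\qquad aq^*=n,\qquad n-a=a(q-1)+q>1.$$

\subsection{Properties of the nonlinearity}
Put $\ht U:=\max_iu_i^{1/a_i}$. By (F1) and (F2),
\begin{equation}\label{eq:euler}
nF=\sum_ia_iu_if_i,\qquad L\,u_i^{p_i^*-1}\le f_i(U)\le\Lambda\ht U^{n-a_i}
\end{equation}
for some $L,\Lambda>0$. If $U$ is a solution, so is its \emph{rescaling}
$$U_{z,r}(x):=\bigl(r^{a_i}u_i(z+rx)\bigr)_i.$$

\begin{lem}\label{lem:barrier}
There are $\epsilon_0,C_0>0$ such that, for each $\rho>0$, the system \eqref{eq:system} has a positive supersolution $\bar G$ in $\{|x|\ge\rho\}$ with $\bar g_i^{1/a_i}\ge\epsilon_0/\rho$ on $\partial B_\rho$ and $\ht{\bar G}\le C_0\rho^{p'-1}|x|^{-p'}$.
\end{lem}

\begin{proof}
By scaling, assume $\rho=1$. Put $\gamma=p'a_i\le\alpha_i$ and
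$$\bar g_i(r)=\epsilon^{a}\int_r^\infty s^{-\gamma-1}(2-s^{1-p'})^{1/(q-1)}\,ds.$$
Then $\bar g_i$ is comparable to $\epsilon^ar^{-\gamma}$. Since $n-q-\gamma(q-1)\ge0$, we have
$$-\Delta_q\bar g_i\ge(p'-1)\epsilon^{a(q-1)}r^{-\gamma(q-1)-q-p'+1},\qquad
f_i(\bar G)\le C\epsilon^{a(q-1)+q}r^{-\gamma(q-1)-p'q}.$$
As $q+p'-1\le p'q$, it suffices to take $\epsilon$ small.
\end{proof}

We also use the doubling argument of \cite{PQS}. Let $U$ be entire, $\ht{U(x)}>0$ and $A>0$. Then there is $z$ such that
\begin{equation}\label{eq:doubling}
\begin{gathered}
|z-x|\le\frac{2A}{\ht{U(x)}},\qquad \ht{U(z)}\ge\ht{U(x)},\\
\ht U\le2\ht{U(z)}\quad\text{in }B_{A/\ht{U(z)}}(z).
\end{gathered}
\end{equation}
To find $z$, start at $x$, and move to a point violating the last inequality for as long as there is one. The process stops because $U$ is locally bounded.

\subsection{Regularity and supersolutions}
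Bounded solutions of $-\Delta_qu=g$ with bounded $g$ satisfy local $C^{1,\gamma}$ estimates \cite{T}. The estimates hold up to a sphere on which the boundary values are $C^{1,\gamma}$ \cite{Li}. In particular, our solutions are $C^1$, and locally bounded families of solutions are precompact in $C^1_\loc$. We use freely the comparison principle and the Harnack and weak Harnack inequalities \cite{HKM,Tr}. A component that vanishes at a point vanishes identically.

\begin{lem}\label{lem:super}
Let $0\le u\in C^1(B_{16r})$ satisfy $-\Delta_qu=g\ge0$. Then, for $t>0$,
\begin{equation}\label{eq:cacc}
\int_{B_r\cap\{u\le t\}}|\nabla u|^q\le Ct^qr^{n-q},\qquad \int_{B_r}g\le Cr^{n-q}\Bigl(\inf_{B_r}u\Bigr)^{q-1}.
\end{equation}
If also $g\ge Lu^{q^*-1}$, then
\begin{equation}\label{eq:mass}
\inf_{B_r}u\le Cr^{-a},\qquad |B_r\cap\{u\ge t\}|\le Ct^{1-q^*}r^{a}.
\end{equation}
\end{lem}

\begin{proof}
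For the first estimate, test with $\varphi^q(t-u)_+$, where $\varphi$ is a cutoff. The second is a consequence of the lower Wolff potential estimate \cite[Theorem~1.6]{KM}. If $g\ge Lu^{q^*-1}$, it gives $\inf_{B_r}u\le Cr^{-a}$, and then $\int_{B_r}u^{q^*-1}\le Cr^a$.
\end{proof}

\begin{lem}\label{lem:conv}
Let $w_j$ be uniformly Lipschitz functions with $-\Delta_qw_j\ge-C$, and let $w_j\to w$ uniformly. Then $\nabla w_j\to\nabla w$ in $L^q_\loc$.
\end{lem}

\begin{proof}
Test with $\varphi\,(w-w_j+\|w-w_j\|_\infty)$, where $\varphi\ge0$ is a cutoff. This gives
$$\limsup_j\int\varphi\,|\nabla w_j|^{q-2}\nabla w_j\cdot\nabla(w_j-w)\le0.$$
The conclusion follows from weak convergence and the strict monotonicity of $\xi\mapsto|\xi|^{q-2}\xi$.
\end{proof}

\subsection{The stress and Pohozaev identities}
Let $u\in C^1$ solve $-\Delta_qu=g$ with $g$ continuous. By \cite[Lemma~1]{DMS}, in the sense of distributions,
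\begin{equation}\label{eq:stress}
\operatorname{div}\Bigl(|\nabla u|^{q-2}\nabla u\otimes\nabla u-\frac1q|\nabla u|^q\,\mathrm{Id}\Bigr)=-g\nabla u.
\end{equation}
Let $\nu=x/|x|$, and define
$$Z_i(u):=a_iu+x\cdot\nabla u,\qquad \pi_i(u):=Z_i(u)|\nabla u|^{p_i-2}u_\nu-\frac{|x|}{p_i}|\nabla u|^{p_i}.$$
Combining \eqref{eq:stress} with the equation tested against $u$, we get, for a solution in a ball,
\begin{equation}\label{eq:poh}
\int_{\partial B_\rho}\pi_i(u)=-\int_{B_\rho}g\,Z_i(u).
\end{equation}
The corresponding formula holds in annuli. By \eqref{eq:euler}, $\operatorname{div}(xF(U))=\sum_if_i(U)Z_i(u_i)$. Therefore the flux
$$\Po_\rho(U):=\int_{\partial B_\rho}\Bigl(\sum_i\pi_i(u_i)+\rho F(U)\Bigr)$$
is independent of $\rho$ for a solution in an annulus, and it vanishes for a solution in a ball.

\section{Symmetry below linear growth}\label{sec:sym}

In this section $F$ is as in Theorem~\ref{thm:sublinear}, and $U$ is an entire solution.

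\subsection{The minimum over segments}
For $e\in\Sph$ and $\lambda\in\R$, let $\Pi=\{x\cdot e=\lambda\}$. On the half-space $\Pi\times(0,\infty)$ define
$$w_i(y,r):=\min_{|s|\le r}u_i(y+se),\qquad W:=(w_i),\qquad U^\pm(y,r):=U(y\pm re).$$
Each $w_i$ is locally Lipschitz and nonincreasing in $r$.

Suppose the minimum defining $w_i(y_0,r_0)$ is attained at $s_0$, and choose the sign so that $\pm s_0\ge0$. Then $u_i(y+s_0e\pm(r-r_0)e)$ touches $w_i$ from above at $(y_0,r_0)$. So, if $w_i$ is differentiable there,
\begin{equation}\label{eq:gradw}
\nabla w_i(y_0,r_0)=(\nabla_yu_i,\pm\partial_eu_i)(y_0+s_0e).
\end{equation}
If $|s_0|<r_0$, then $\partial_eu_i$ vanishes at $y_0+s_0e$. Hence, almost everywhere,
\begin{equation}\label{eq:endpoint}
|\nabla w_i|^{p_i-1}|\partial_rw_i|\le\sum_\pm|\nabla u_i^\pm|^{p_i}\,\mathbf 1_{\{w_i=u_i^\pm\}}.
\end{equation}

\begin{lem}
The distribution $\kappa_i:=-\Delta_{p_i}w_i-f_i(W)$ is a nonnegative measure on $\Pi\times(0,\infty)$.
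\end{lem}

\begin{proof}
Fix $z_0=(y_0,r_0)$ and $\epsilon>0$. For $|r-r_0|<r_0/3$, $W$ is the componentwise infimum of the solutions
$$\tilde U(y,r)=U(y\pm(r-\tau)e),\qquad 0\le\tau\le4r_0/3.$$
Given $\delta>0$, in a small neighborhood of $z_0$ only the members with $\tilde u_i(z_0)\le w_i(z_0)+\delta$ contribute to $w_i$. These members satisfy $\tilde u_j\ge w_j$ for all $j$. By cooperativity and continuity, if $\delta$ and the neighborhood are small, they satisfy
$$-\Delta_{p_i}\tilde u_i\ge f_i(W(z_0))-\epsilon.$$
This inequality is preserved by finite minima, and then by the infimum, thanks to Lemma~\ref{lem:conv}. Thus $\kappa_i\ge-2\epsilon$ near $z_0$. A partition of unity finishes the proof.
\end{proof}

Define the \emph{defect measure}
$$\K_{e,\lambda}:=\sum_i\delta_i\,\kappa_i,\qquad \delta_i(y,r):=\liminf_{h\to0^+}\frac{w_i(y,r-h)-w_i(y,r)}h\ge0.$$
With $e_r$ the unit vector in the $r$-direction, put
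\begin{align*}
\T(W)&:=\sum_i\Bigl(|\nabla w_i|^{p_i-2}\partial_rw_i\,\nabla w_i-\frac1{p_i}|\nabla w_i|^{p_i}e_r\Bigr)+F(W)e_r,\\
S_e(U)&:=\sum_i\Bigl(|\nabla u_i|^{p_i-2}(\partial_eu_i)^2-\frac1{p_i}|\nabla u_i|^{p_i}\Bigr)+F(U).
\end{align*}

\begin{prop}\label{prop:stress}
For every Lipschitz function $\zeta\ge0$ with compact support in $\Pi\times[0,\infty)$,
\begin{equation}\label{eq:main}
\int_\Pi\zeta(y,0)S_e(U)\,dy+\int\zeta\,d\K_{e,\lambda}\le-\iint\T(W)\cdot\nabla\zeta\,dy\,dr.
\end{equation}
\end{prop}

\begin{proof}
First let $\zeta$ vanish near $r=0$. Write $w_i^h(y,r)=w_i(y,r-h)$, and test $\kappa_i$ with $\zeta(w_i^h-w_i)\ge0$. By convexity,
\begin{align*}
\int\zeta(w_i^h-w_i)\,d\kappa_i\le{}&\iint\frac\zeta{p_i}\bigl(|\nabla w_i^h|^{p_i}-|\nabla w_i|^{p_i}\bigr)\\
&+\iint(w_i^h-w_i)\bigl(|\nabla w_i|^{p_i-2}\nabla w_i\cdot\nabla\zeta-\zeta f_i(W)\bigr).
\end{align*}
Divide by $h$, move the first difference quotient on the right onto $\zeta$, and sum over $i$. Fatou's lemma and the identity $\sum_if_i(W)\partial_rw_i=\partial_rF(W)$ give
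$$\int\zeta\,d\K_{e,\lambda}\le-\iint\T(W)\cdot\nabla\zeta.$$

For general $\zeta$, apply this to $\zeta\min\{1,(r/\epsilon-1)_+\}$ and let $\epsilon\to0$. By \eqref{eq:gradw}, $\T(W)\cdot e_r\to S_e(U)$ locally uniformly as $r\to0$, outside a null set. This yields \eqref{eq:main}.
\end{proof}

\subsection{Balanced chords}
Let $u\in C^1(\R^n)$. A segment $[x,\bar x]$ with direction $e$ is a \emph{chord} of $u$ if
$$u(x)=u(\bar x),\qquad u>u(x)\ \text{ on }(x,\bar x),\qquad \partial_eu(x)>0>\partial_eu(\bar x).$$
The chord is \emph{balanced} if
\begin{equation}\label{eq:balanced}
\nabla u(\bar x)=\nabla u(x)-2\partial_eu(x)\,e.
\end{equation}
We measure the defect near a point $z$ by
$$\D(U;z,\rho):=\fint_{\Sph}\int_\R\K_{e,\lambda}\bigl((\Pi\cap B_\rho(z))\times(0,\rho)\bigr)\,d\lambda\,de.$$

\begin{lem}\label{lem:lsc}
Let $U_j\to U$ in $C^1_\loc(\R^n)$ be entire solutions with $\D(U_j;0,\rho)\to0$ for every $\rho$. Then all chords of all components of $U$ are balanced.
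\end{lem}

\begin{proof}
Suppose that $u=u_i$ has an unbalanced chord. By the implicit function theorem, the chord persists when $(x,e)$ is perturbed, and $\bar x$ is a $C^1$ function of $(x,e)$. Differentiating $u(\bar x)=u(x)$ shows that the $x$-gradient of $(x+\bar x)\cdot e$ vanishes if and only if \eqref{eq:balanced} holds. Hence, for an open set of pairs $(e,\lambda)$, the hyperplane $\Pi$ is the perpendicular bisector of an unbalanced chord.

After passing to a subsequence, we can fix such a pair for which the defect measures of $U_j$ tend to zero on bounded sets. Let $y_0$ be the midpoint of the corresponding chord and $r_0$ its half-length. In a neighborhood $\mathcal N$ of $(y_0,r_0)$ we have
$$w_i=\min\{u^+,u^-\},\qquad \partial_ru^\pm\le-c<0,$$
and the same holds for $U_j$ when $j$ is large. Thus $\delta_i\ge c$ in $\mathcal N$ for $U_j$, so the measures $\kappa_i$ of $U_j$ tend to zero in $\mathcal N$. By Lemma~\ref{lem:conv}, $-\Delta_{p_i}w_i=f_i(W)$ in $\mathcal N$. Hence $w_i\in C^1(\mathcal N)$. Both $u^+$ and $u^-$ touch $w_i$ from above at $(y_0,r_0)$, so their gradients agree there. This is \eqref{eq:balanced}, a contradiction.
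\end{proof}

The next lemma is a version of Brock's local symmetry \cite{Br}.

\begin{lem}\label{lem:rigid}
Let $0\le u\in C^1(\R^n)$ satisfy $-\Delta_qu\ge0$. If all chords of $u$ are balanced, then $u$ is radial and nonincreasing about some point.
\end{lem}

\begin{proof}
\noindent{\bf Step 1: A sphere through each regular point.}
Let $\nabla u(x)\ne0$ and $\omega=\nabla u(x)/|\nabla u(x)|$. For $e$ in the hemisphere $\mathcal H=\{e\cdot\omega>0\}$, let $\ell(e)\in(0,\infty]$ be the first $s>0$ with $u(x+se)=u(x)$. The weak Harnack inequality for $u-\inf u$ shows that $\{u>u(x)\}$ has density zero at infinity. So $\ell(e)<\infty$ for some $e$.

For any such $e$, put $\bar x=x+\ell(e)e$. Take regular values $t\downarrow u(x)$ of the function $s\mapsto u(x+se)$. The components of $\{s:u(x+se)>t\}$ containing $\ell(e)/2$ give chords converging to $[x,\bar x]$. Therefore \eqref{eq:balanced} holds for $[x,\bar x]$, which is then itself a chord.

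It follows that $\{\ell<\infty\}$ is open and that $\ell$ is $C^1$ there. Differentiating $u(x+\ell(e)e)=u(x)$ and using \eqref{eq:balanced}, we find that $\ell(e)/(e\cdot\omega)$ is locally constant. Each component of $\{\ell<\infty\}$ is therefore also closed in $\mathcal H$. Hence $\ell(e)=2\rho\,e\cdot\omega$ on all of $\mathcal H$, for some $\rho>0$. In other words, $x$ lies on a sphere $\Sigma_x$ on which $u$ is constant and $\nabla u$ is $|\nabla u(x)|$ times the inner unit normal.

\medskip\noindent{\bf Step 2: The spheres are concentric.}
Near $\Sigma_x$ the level sets of $u$ are connected regular hypersurfaces. By Step 1 they are spheres, and $|\nabla u|=k(u)$ for a continuous function $k>0$. If $\Psi'=1/k$ and $\Psi(u(x))=0$, then $\Psi(u)$ is a $C^1$ function with unit gradient that vanishes on $\Sigma_x$. So it is the signed distance to $\Sigma_x$, and $u$ is radial near $\Sigma_x$.

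Consequently, each component of $\{\nabla u\ne0\}$ is an annulus $\{r_1<|x-z|<r_2\}$ on which $u$ is radial and decreasing. There $r^{n-1}|u'|^{q-1}$ is nondecreasing, which forces $r_2=\infty$. Thus there is at most one component, and $u$ is constant on its complement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sublinear}]
Fix $(e,\lambda)$. Let $\chi(t)=\min\{1,(2-t)_+\}$ and $\zeta=\chi(|y|/R)\chi(r/R)$. By \eqref{eq:stress},
$$\int_\Pi\zeta(y,0)S_e(U)\,dy=-\iint\T(U^+)\cdot\nabla\zeta.$$
Subtract this from \eqref{eq:main}. We have $\partial_r\zeta\le0$, and $F(W)\le F(U^+)$ because $f_i\ge0$. So the terms containing $F$, and the terms $-|\nabla w_i|^{p_i}e_r/p_i$, have the favorable sign. By \eqref{eq:endpoint},
$$\int\zeta\,d\K_{e,\lambda}\le\frac CR\sum_i\int_{B_{4R}}|\nabla u_i|^{p_i}.$$
Now \eqref{eq:sublinear} gives $\K_{e,\lambda}=0$. Apply Lemma~\ref{lem:lsc} to the constant sequence, and then Lemma~\ref{lem:rigid}.
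\end{proof}

\begin{rem}\label{rem:center}
Assume (F1)--(F2), and let the components of an entire solution of \eqref{eq:system} be radial about $z_1$ and $z_2$. A nonzero component has a positive source. So it is strictly decreasing, and its gradient vanishes only at its center. If both components are nonzero, then $z_1=z_2$. Otherwise, reflect in the hyperplane through $z_1$ orthogonal to $z_2-z_1$. This preserves $u_1$, and hence $f_1(U)$, but it changes $u_2$ at every point off the hyperplane. That contradicts (F2).
\end{rem}

\section{A radial blow-up limit}\label{sec:limit}

From now on we assume (F1)--(F3). A solution is called \emph{radial} if both components are radial about the origin.

\begin{prop}\label{prop:limit}
Let $U\not\equiv0$ be a bounded entire solution of \eqref{eq:system}. Then some sequence of rescalings of $U$ converges in $C^1_\loc(\R^n)$ to a nonzero radial solution.
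\end{prop}

\begin{proof}
We may assume $\ht U\le1$. Let $R=2^K$ and $\eta(x)=(1+|x|/R)^{-2n}$. Then $|\nabla\eta|\le C\eta/R$, and the values of $\eta$ at points within distance $4R$ are comparable.

For $0\le k\le K$, let $\mathcal Q_k$ be the family of dyadic cubes of side $2^k$ that meet $\{\ht U\ge2^{-k}\}$. Choose in each such cube $Q$ a point $x_Q$ of this set, and put
$$N_k:=\sum_{Q\in\mathcal Q_k}\eta(x_Q)\le C2^{n(K-k)},\qquad N:=\max_kN_k,\qquad E:=1+\sum_{k=0}^K2^{k-K}N_k.$$

\medskip\noindent{\bf Step 1: Estimates by levels.}
Let $u$ be a component. The set $\{2^{-k}\le u^{1/a}<2^{1-k}\}$ is covered by $\mathcal Q_k$. By \eqref{eq:cacc} and H\"older's inequality, the integrals of
$$|\nabla u|^q,\qquad u|\nabla u|^{q-1},\qquad u$$
over its intersection with one cube are at most $C$, $C2^k$ and $C2^{k(n-a)}$ respectively. The same bounds, with $k=K$, hold for the set $\{u^{1/a}<1/R\}$ in every cube of side $R$. Summing, and using $n-a>1$, we obtain
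\begin{gather}
\int_{B_R}|\nabla u|^q\le C+C(K+1)N,\label{eq:log}\\
\int\eta\Bigl(|\nabla u|^q\min\Bigl\{1,\frac1{Ru^{1/a}}\Bigr\}+\frac{u|\nabla u|^{q-1}}R+\frac u{R^{n-a}}\Bigr)\le CE.\label{eq:levels}
\end{gather}
If $N$ stays bounded along a sequence $K\to\infty$, then \eqref{eq:log}, Theorem~\ref{thm:sublinear} and Remark~\ref{rem:center} show that a translate of $U$ is radial. So we may assume that $N\to\infty$.

\medskip\noindent{\bf Step 2: The total defect is $o(N)$.}
Use $\zeta=\eta(y)\chi(r/R)$ in \eqref{eq:main}, with $\chi$ as above. This is allowed by approximation, since $U$ and $\nabla U$ are bounded. Integrate over $\lambda$ and average over $e$. We claim that
\begin{equation}\label{eq:total}
\D_R:=\fint_{\Sph}\int_\R\int\zeta\,d\K_{e,\lambda}\,d\lambda\,de\le CE.
\end{equation}

By \eqref{eq:euler},
$$\fint_{\Sph}S_e(U)\,de=\frac1n\sum_ia_i\bigl(u_if_i(U)-|\nabla u_i|^{p_i}\bigr).$$
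Testing the equations with $\eta u_i$ and using \eqref{eq:levels}, we see that the first term of \eqref{eq:main} contributes at most $CE$ in absolute value.

On the right side of \eqref{eq:main}, the integrand $-\T(W)\cdot\nabla\zeta$ vanishes for $r>2R$, and elsewhere it is at most
$$\frac CR\,\eta(y)\sum_i\Bigl(|\nabla w_i|^{p_i-1}|\partial_rw_i|+w_i^{p_i^*}\mathbf 1_{\{r>R\}}\Bigr).$$
To estimate it, let $\theta(x,r,t)$ be the proportion of directions $e$ such that $u\ge t$ on $[x,x+re]$. These segments fill the same proportion of $B_r(x)$. So \eqref{eq:mass} gives
$$\theta(x,r,t)\le Ct^{1-q^*}r^{a-n}=C(rt^{1/a})^{a-n}.$$

For the gradient terms, use \eqref{eq:endpoint} and change variables to $x=y\pm re$. The condition $w_i=u_i^\pm$ implies that $u\ge u(x)$ on a segment of length $2r$ starting at $x$. These terms therefore contribute at most
$$\frac CR\int\eta|\nabla u|^q\int_0^{2R}\theta(x,2r,u(x))\,dr\,dx\le C\int\eta|\nabla u|^q\min\Bigl\{1,\frac1{Ru^{1/a}}\Bigr\}.$$
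For the remaining terms, if $r>R$, then
$$\fint_{\Sph}w_i(y,r)^{q^*}de\le C\int_0^{u(y)}t^{q^*-1}\theta(y,r,t)\,dt\le CR^{a-n}u(y).$$
Thus \eqref{eq:total} follows from \eqref{eq:levels}.

For every integer $J\ge1$ we have $E\le C2^{-J}N+C2^{nJ}$. Hence $\D_R/N\to0$ as $K\to\infty$.

\medskip\noindent{\bf Step 3: Selection of a point.}
Choose $k$ with $N_k=N$. Since $N\to\infty$, we have $K-k\to\infty$. Fix $A\ge1$. There is a subfamily of $\mathcal Q_k$ whose cubes are at mutual distance at least $10A2^k$, and whose total weight $\sum\eta(x_Q)$ is at least $c_AN$.

Apply \eqref{eq:doubling} at each of the points $x_Q$. We get points $z_Q$ and radii $r_Q=1/\ht{U(z_Q)}\le2^k$ for which the balls $B_{Ar_Q}(z_Q)$ are disjoint. For large $K$,
$$\sum_Q\eta(x_Q)\,\D(U;z_Q,Ar_Q)\le C\D_R.$$
So, for some $Q$, we have $\D(U;z_Q,Ar_Q)\le C_A\D_R/N$, which tends to zero as $K\to\infty$.

The defect is scale invariant: $\D(U_{z,r};0,A)=\D(U;z,Ar)$. Letting $A=j$ and taking $K$ large, we obtain rescalings $U_j$ with
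$$\ht{U_j(0)}=1,\qquad \ht{U_j}\le2\ \text{ in }B_j,\qquad \D(U_j;0,j)\le1/j.$$
A subsequence converges in $C^1_\loc$ to a nonzero solution. By Lemmas~\ref{lem:lsc} and~\ref{lem:rigid} and Remark~\ref{rem:center}, this solution is radial after a translation.
\end{proof}

\section{Proof of the Liouville theorem and the Harnack inequality}\label{sec:iso}

\subsection{Comparison with the exterior problem}
Let $U$ be a positive solution near $\overline B_\rho$. Write $U^{\{1\}}=(u_1,0)$, $U^{\{2\}}=(0,u_2)$ and $U^{\{1,2\}}=U$. We call $\partial B_\rho$ a \emph{good sphere} for $U$ if one of the following conditions holds.
\begin{itemize}
\item[(A)] $Z_1(u_1)<0$ and $Z_2(u_2)<0$ on $\partial B_\rho$. In this case we set $I=\{1,2\}$.
\item[(B)] For some $i$, $Z_i(u_i)<0$ on $\partial B_\rho$ and $\Po_\rho(U^{\{i\}})>0$. In this case we set $I=\{i\}$.
\end{itemize}

\begin{prop}\label{prop:iso}
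Let $\partial B_\rho$ be a good sphere for a positive solution $U$.
\begin{itemize}
\item[(i)] If $U$ is entire, then $U$ has finite energy and a translate of $U$ is radial. Moreover, $U$ is minimal in the following sense. If $\rho'\ge\rho$, and $G'$ is a positive supersolution in $\{|x|\ge\rho'\}$ with $G'\ge U$ on $\partial B_{\rho'}$, then $G'\ge U$ in $\{|x|\ge\rho'\}$.
\item[(ii)] If $U$ is a solution near $\overline B_\Gamma$, where $\Gamma>\rho$, and $\rho\ht U\le\epsilon_0$ on $\partial B_\rho$, then
$$\min_i\min_{\partial B_\Gamma}u_i^{1/a_i}\le C_0\rho^{p'-1}\Gamma^{-p'}.$$
\end{itemize}
\end{prop}

\begin{proof}
In case (i) put $\Gamma=\infty$. In case (ii) suppose that the conclusion fails. Then the supersolution of Lemma~\ref{lem:barrier} satisfies $\bar G\ge U$ on $\partial B_\rho$ and $\bar G<U$ on $\partial B_\Gamma$, componentwise.

\medskip\noindent{\bf Step 1: An exterior solution of finite energy.}
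Let $A_T=B_T\setminus\overline B_\rho$ with $T$ large. Define $G^k$ as follows. Its components with $i\notin I$ are zero. For $i\in I$,
$$-\Delta_{p_i}g_i^{k}=f_i(G^{k-1})\ \text{ in }A_T,\qquad g_i^k=u_i\ \text{ on }\partial B_\rho,\qquad g_i^k=0\ \text{ on }\partial B_T,$$
where $k\ge0$ and $G^{-1}=0$. By (F2) and comparison, the sequence $G^k$ increases. In case (i), induction gives $G^k\le U$. In case (ii), it gives first $G^k\le\bar G$, and then $G^k\le U$ in $B_\Gamma\setminus B_\rho$. So $G^k$ converges to a solution $G_T$ of the equations with $i\in I$.

Consider the functional
$$\mathcal E(G)=\int_{A_T}\Bigl(\sum_i\frac1{p_i}|\nabla g_i|^{p_i}-F(G)\Bigr).$$
By (F2), $F(G^k)-F(G^{k-1})\ge\sum_if_i(G^{k-1})(g_i^k-g_i^{k-1})$. Also, $G^k$ minimizes the convex functional in which the source is frozen at $G^{k-1}$. Hence $\mathcal E(G^k)\le\mathcal E(G^{k-1})$ for $k\ge1$. It follows that $\mathcal E(G_T)\le\mathcal E(G^0)\le C$, uniformly in $T$.

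The $C^1$ estimates up to $\partial B_\rho$ are uniform in $T$ as well. Testing the equations with the components of $G_T$ therefore gives
$$\int_{A_T}|\nabla g_i|^{p_i}=\int_{A_T}g_if_i(G_T)+O(1).$$
By \eqref{eq:euler}, $F=\sum_ig_if_i/p_i^*$, and so
$$\mathcal E(G_T)=\frac1n\sum_i\int_{A_T}g_if_i(G_T)+O(1).$$
Thus $\int|\nabla g_i|^{p_i}$ and $\int g_i^{p_i^*}$ are bounded uniformly in $T$.

Along a sequence $T\to\infty$ we obtain a finite-energy solution $G$ of the equations with $i\in I$ in $\{|x|>\rho\}$. It is $C^1$ up to $\partial B_\rho$, equals $U^I$ on $\partial B_\rho$, and satisfies $G\le U$ in $B_\Gamma\setminus B_\rho$. The flux $\Po_r(G)$ is constant in $r$. By H\"older's inequality and the finiteness of the energy, its average over $(r,2r)$ tends to zero as $r\to\infty$. Hence $\Po_\rho(G)=0$.

\medskip\noindent{\bf Step 2: Comparison of the fluxes.}
Let $i\in I$. On $\partial B_\rho$, the functions $g_i$ and $u_i$ have the same values and the same tangential gradient $\xi$, and $\partial_\nu g_i\le\partial_\nu u_i$. Regard $\pi_i$ as a function of the normal derivative $\sigma$. Its derivative is
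$$(au_i+\rho\sigma)\,\frac{\partial}{\partial\sigma}\Bigl[(|\xi|^2+\sigma^2)^{\frac{q-2}2}\sigma\Bigr].$$
This is negative for $\sigma\le\partial_\nu u_i$, because $Z_i(u_i)<0$. Therefore
$$0=\Po_\rho(G)\ge\Po_\rho(U^I),$$
with equality only if the normal derivatives agree everywhere on $\partial B_\rho$. This excludes (B). In case (A) we have $\Po_\rho(U)=0$, so $\nabla G=\nabla U$ on $\partial B_\rho$.

\medskip\noindent{\bf Step 3: Gluing.}
Let $\hat U$ equal $U$ in $B_\rho$ and $G$ outside. It is a positive entire solution of finite energy. By Theorem~\ref{thm:sublinear} and Remark~\ref{rem:center}, it is radial about some point $z$, and $\nabla\hat u_i\ne0$ away from $z$.

In $B_\Gamma$ we have $\hat u_i\le u_i$ and $-\Delta_{p_i}\hat u_i\le-\Delta_{p_i}u_i$. Near a contact point other than $z$, the difference $u_i-\hat u_i$ is a nonnegative supersolution of a uniformly elliptic linear equation, so it vanishes. The contact set contains $B_\rho$, and $B_\Gamma\setminus\{z\}$ is connected. Hence $U=\hat U$ in $B_\Gamma$.

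In case (ii) this contradicts $G\le\bar G<U$ on $\partial B_\Gamma$. In case (i) it gives $U=G$ outside $B_\rho$. Minimality follows because, by induction, every $G^k$ lies below $G'$ in $B_T\setminus B_{\rho'}$.
\end{proof}

\subsection{Existence of good spheres}

\begin{lem}\label{lem:ode}
A positive radial entire solution $V$ satisfies {\rm(A)} for arbitrarily large $\rho$. Moreover, $|x|\ht{V(x)}\to0$ as $|x|\to\infty$.
\end{lem}

\begin{proof}
With $r=e^t$, put
$$\phi_i=r^{a_i}v_i,\qquad \xi_i=-r^{a_i+1}v_i'>0,\qquad H_i=\frac{p_i-1}{p_i}\xi_i^{p_i}-a_i\phi_i\xi_i^{p_i-1}.$$
The $\phi_i$ are bounded by \eqref{eq:mass}, and they tend to zero as $t\to-\infty$. The system and the identity $\Po_r(V)=0$ become
\begin{equation}\label{eq:ode}
\dot\phi_i=a_i\phi_i-\xi_i,\qquad \frac d{dt}\xi_i^{p_i-1}=f_i(\phi)-a_i\xi_i^{p_i-1},\qquad H_1+H_2+F(\phi)=0.
\end{equation}
In particular $\dot H_i=-f_i(\phi)\dot\phi_i$. Note that $\dot\phi_i=r^{a_i}Z_i(v_i)$. We use three facts.
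\begin{itemize}
\item[(a)] For fixed $\phi_i$, the quantity $H_i$ is smallest when $\dot\phi_i=0$.
\item[(b)] If one of $\phi_1,\phi_2$ is constant on an interval, so is the other. Indeed, if $\phi_i$ is constant, then $f_i(\phi)$ is constant by \eqref{eq:ode}, and (F2) applies.
\item[(c)] At a nonzero equilibrium of the differential equations in \eqref{eq:ode}, we have $\xi_i=a_i\phi_i$ and $f_i=a_i^{p_i}\phi_i^{p_i-1}$. By \eqref{eq:euler}, it follows that $H_1+H_2+F=-\frac1n\sum_i(a_i\phi_i)^{p_i}<0$. So the orbit can neither meet nor approach such an equilibrium.
\end{itemize}

\medskip\noindent{\bf Step 1: One good sphere.}
Suppose that $\dot\phi_1$ and $\dot\phi_2$ are never negative at the same time. Let $t_i=\inf\{\dot\phi_i<0\}\in(-\infty,\infty]$, and assume without loss of generality that $t_1\le t_2$.

Suppose first that $t_1=t_2<\infty$. Then $\dot\phi_i(t_1)=0$ and $\ddot\phi_i(t_1)\le0$ for both $i$. If one second derivative were negative, both first derivatives would be negative at some time just after $t_1$. So both second derivatives vanish, which contradicts (c).

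Suppose next that $t_1<t_2$, and take $t_*<t_2$ with $\dot\phi_1(t_*)<0$. We claim that $\dot\phi_1$ has no zero $t'$ with $t_*<t'\le t_2$. Otherwise let $t'$ be the first such zero, and put $\psi=\phi_1(t')$. Choose $s<t_*$ such that $\phi_1(s)=\psi$ and $\phi_1>\psi$ on $(s,t')$. On this interval,
$$\frac d{dt}\bigl[H_1+F(\phi_1,\phi_2)-F(\psi,\phi_2)\bigr]=\bigl[f_2(\phi_1,\phi_2)-f_2(\psi,\phi_2)\bigr]\dot\phi_2\ge0.$$
The right side is not identically zero, by (b) and (F2). Hence $H_1(t')>H_1(s)$, contrary to (a). This proves the claim. If $t_2<\infty$, the claim gives $\dot\phi_1(t_2)<0$. Then both derivatives are negative at some time just after $t_2$, again a contradiction.

It remains to consider $t_2=\infty$. Then $\phi_2$ is nondecreasing and, by the claim, $\phi_1$ is eventually monotone. So $\phi$ converges to a nonzero limit. By \eqref{eq:ode}, each $\xi_i$ converges too, and the limit is an equilibrium. This contradicts (c). Therefore $\dot\phi_1(t_0)<0$ and $\dot\phi_2(t_0)<0$ for some $t_0$.

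\medskip\noindent{\bf Step 2: Large good spheres.}
By Proposition~\ref{prop:iso}(i), $V$ is minimal and has finite energy. Since its components are decreasing, finite energy gives $\phi\to0$ as $t\to\infty$.

For small $h>0$, the translate $\phi(\cdot-h)$ corresponds to a rescaling of $V$, and it lies above $\phi$ at $t_0$. By minimality it lies above $\phi$ on $[t_0,\infty)$. Hence $\dot\phi_i\le0$ there. The open set $\{\dot\phi_1<0\}$ is unbounded. By (b), each of its intervals beyond $t_0$ contains a point where $\dot\phi_2<0$.
\end{proof}

\begin{lem}\label{lem:good}
Let $U_j$ be positive solutions in balls exhausting $\R^n$, and suppose that they converge in $C^1_\loc$ to a nonzero radial solution $V$. Then there is $\rho$ such that, for infinitely many $j$, the sphere $\partial B_\rho$ is good for $U_j$ and $\rho\ht{U_j}\le\epsilon_0$ on it.
\end{lem}

\begin{proof}
If $V$ is positive, use Lemma~\ref{lem:ode}. Otherwise we may assume that $V=(v,0)$; the other case is symmetric. Then $v$ is a positive radial solution of $-\Delta_{p_1}v=f_1(1,0)v^{p_1^*-1}$, so it is an Aubin--Talenti profile \cite{GV}. In particular, $r^{\alpha_1}v$ has a positive limit as $r\to\infty$, $r\ht V\to0$, and $Z_1(v)<0$ for large $r$. It suffices to find arbitrarily large good spheres.

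Write $U_j=(u_{1,j},u_{2,j})$, and put $q=p_2$, $s=s_2$ and $\sigma=(n-a_2s)/a_1>0$. By (F1) and (F3), as $u_2\to0$,
\begin{equation}\label{eq:expand}
\begin{aligned}
f_2(u_1,u_2)&=(c_2+o(1))\,u_1^\sigma u_2^{s-1},\\
f_1(u_1,u_2)-f_1(u_1,0)&=\Bigl(\frac{c_2\sigma}s+o(1)\Bigr)u_1^{\sigma-1}u_2^s,
\end{aligned}
\end{equation}
locally uniformly in $u_1>0$. The second formula follows by integrating the first in $u_2$ and using \eqref{eq:euler}.

\medskip\noindent{\bf Step 1: The limit of the small component.}
If $s<q$, then $-\Delta_qu_{2,j}\ge\Lambda_ju_{2,j}^{q-1}$ in $B_1$ with $\Lambda_j\to\infty$. This contradicts \eqref{eq:cacc}, so $s\ge q$.

Put $\epsilon_j=u_{2,j}(0)$. By the Harnack inequality, a subsequence of $u_{2,j}/\epsilon_j$ converges in $C^1_\loc$ to a function $h>0$ satisfying
$$-\Delta_qh=b\,h^{q-1},\qquad b=\begin{cases}c_2v^\sigma,&s=q,\\0,&s>q.\end{cases}$$
If $s>q$, then $h\equiv1$.

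Let $s=q$. Then $\sigma\alpha_1=qp_1/(p_1-1)>q$, so $|x|^qb\to0$ at infinity. As $\rho\to\infty$, the functions $h(\rho x)/h(\rho e_1)$ therefore converge along subsequences, in $C^1_\loc(\R^n\setminus\{0\})$, to positive $q$-harmonic functions. Every such function has the form $A|x|^{-\alpha_2}+B$ with $A,B\ge0$. Indeed, it is $A|x|^{-\alpha_2}+O(1)$ near the origin and has a finite limit $B$ at infinity \cite{Se,KV}, and the formula follows by comparison.

If $A>0$ for some limit, then $Z_2$ of that limit is negative on small spheres, since $\alpha_2>a_2$. Hence $Z_2(h)<0$ on arbitrarily large spheres. On each of these, (A) holds for large $j$, and we are done.

Otherwise, $|x||\nabla h|=o(h)$ at infinity. We claim that $h$ is then radial. Let $\tilde h$ be a rotation of $h$ and $\epsilon>0$. On all large spheres, $\tilde h<(1+\epsilon)h$. Both sides solve the same homogeneous equation. By Picone's identity, their ratio is locally constant on the set where $\tilde h>(1+\epsilon)h$ inside such a sphere. This set is therefore empty, and the claim follows.

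\medskip\noindent{\bf Step 2: The sign of the partial flux.}
In the remaining cases $h$ is radial and nonincreasing, and $rh'=o(h)$. By \eqref{eq:poh} and \eqref{eq:euler},
$$\Po_\rho(U_j^{\{1\}})=-\int_{B_\rho}\bigl[f_1(U_j)-f_1(u_{1,j},0)\bigr]Z_1(u_{1,j}).$$
By \eqref{eq:expand}, $\epsilon_j^{-s}\Po_\rho(U_j^{\{1\}})\to(c_2/s)J(\rho)$, where
$$J(\rho):=-\sigma\int_{B_\rho}v^{\sigma-1}Z_1(v)h^s=s\int_{B_\rho}v^\sigma h^{s-1}Z_2(h)-\rho\int_{\partial B_\rho}v^\sigma h^s.$$
The last equality is an integration by parts, using $a_1\sigma+a_2s=n$.

If $s>q$, then $Z_2(h)=a_2$. If $s=q$, then \eqref{eq:poh} for the radial function $h$ gives
$$\int_{B_\rho}v^\sigma h^{q-1}Z_2(h)=\Bigl(a_2h(\rho)-\frac{q-1}q\rho|h'(\rho)|\Bigr)\int_{B_\rho}v^\sigma h^{q-1}.$$
In both cases, as $\rho\to\infty$,
$$J(\rho)\ge h(\rho)^s\Bigl[(a_2s-o(1))\int_{B_\rho}v^\sigma-\rho\int_{\partial B_\rho}v^\sigma\Bigr].$$
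Since $r^{\alpha_1}v$ has a positive limit,
$$\frac{\rho\int_{\partial B_\rho}v^\sigma}{\int_{B_\rho}v^\sigma}\to(n-\sigma\alpha_1)_+<n-\sigma a_1=a_2s.$$
Thus $J(\rho)>0$ for all large $\rho$. For each such $\rho$, condition (B) holds when $j$ is large.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
By \eqref{eq:doubling} with $A\to\infty$, a sequence of rescalings of $U$ converges to a bounded nonzero entire solution. By Proposition~\ref{prop:limit} and a diagonal argument, another sequence of rescalings of $U$ converges to a nonzero radial solution. By Lemma~\ref{lem:good}, one of these rescalings has a good sphere. Proposition~\ref{prop:iso}(i) and Remark~\ref{rem:center} now give the symmetry, the strict monotonicity and the finiteness of the energy.

For the decay estimate, translate the center to the origin. By Lemma~\ref{lem:ode}, there is a good sphere $\partial B_\rho$ on which $\rho\ht U\le\epsilon_0$. By minimality, $U$ lies below the supersolution of Lemma~\ref{lem:barrier} outside $B_\rho$.
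\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
By scaling, take $R=1$. Suppose that there are positive solutions $U_j$ in $B_3$ with
$$\mathfrak m_j^{p-1}\sup_{B_1}\ht{U_j}\to\infty,\qquad \mathfrak m_j:=\min_i\inf_{B_2}u_{i,j}^{1/a_i}.$$
Let $x_j$ maximize $(2-|x|)^p\ht{U_j(x)}$ on $\overline B_2$, and put
$$M_j=\ht{U_j(x_j)},\qquad d_j=\frac{2-|x_j|}2,\qquad \Gamma_j=d_jM_j.$$
The rescalings $\tilde U_j=(U_j)_{x_j,1/M_j}$ satisfy $\ht{\tilde U_j(0)}=1$. In $B_{\Gamma_j}$ they satisfy
$$\ht{\tilde U_j}\le2^p,\qquad \min_i\tilde u_{i,j}^{1/a_i}\ge\tilde{\mathfrak m}_j:=\mathfrak m_j/M_j.$$
Moreover,
$$\Gamma_j^{p'}\tilde{\mathfrak m}_j=\bigl(d_j^pM_j\mathfrak m_j^{p-1}\bigr)^{1/(p-1)}\to\infty.$$
Since $\tilde{\mathfrak m}_j\le1$, this gives $\Gamma_j\to\infty$. Along a subsequence, $\tilde U_j$ converges to a bounded nonzero entire solution $V^0$.

By Proposition~\ref{prop:limit}, there are $z_k$ and $r_k$ such that $V^0_{z_k,r_k}$ converges to a nonzero radial solution $V$. Choose $j=j(k)$ increasing so fast that the following hold:
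\begin{itemize}
\item $\hat U_k:=(\tilde U_j)_{z_k,r_k}\to V$ in $C^1_\loc$;
\item $|z_k|<\Gamma_j/2$ and $\hat\Gamma_k:=\Gamma_j/(2r_k)\to\infty$;
\item $\hat\Gamma_k^{p'}\,r_k\tilde{\mathfrak m}_j\to\infty$.
\end{itemize}
Then $\hat U_k$ is a positive solution near $\overline B_{\hat\Gamma_k}$, and $\min_i\hat u_{i,k}^{1/a_i}\ge r_k\tilde{\mathfrak m}_j$ there. By Lemma~\ref{lem:good} and Proposition~\ref{prop:iso}(ii), there is a fixed $\rho$ such that
$$r_k\tilde{\mathfrak m}_j\le C_0\rho^{p'-1}\hat\Gamma_k^{-p'}$$
for infinitely many $k$. This contradicts the last property in the list, and \eqref{eq:harnack} follows.
\end{proof}

\end{document}
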